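\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\cC{\mathcal{C}}
\def\CZ{\mathcal{C}_\Z}
\def\CZhat{\widehat{\mathcal{C}}_\Z}
\def\co{\colon}
\def\d{\partial}
\def\chitop{\chi_4^{\mathrm{top}}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Hom}{Hom}

\title{Homology balls and the slice Euler characteristic of links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is unknown whether a knot in $S^3$ that is slice in a homology ball must be slice in $B^4$. We prove that for surfaces bounded by links, homology balls do better than $B^4$. There is a smooth integer homology ball with boundary $S^3$ in which links bound surfaces whose Euler characteristic exceeds the topological slice Euler characteristic by an arbitrarily large amount. We also construct a closed $3$-manifold that embeds smoothly in a homology $4$-sphere and has no locally flat embedding in $S^4$. The examples come from balanced presentations of perfect groups, and the obstruction comes from an extension theorem for unitary representations.
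\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A \emph{homology ball} is a compact $4$-manifold with the integer homology of a point. If concordances are allowed to lie in arbitrary homology cobordisms, the smooth concordance group $\cC$ is replaced by a quotient $\CZ$. If the knots are also allowed to lie in any homology sphere that bounds a smooth homology ball, one gets a larger group $\CZhat$. Matsumoto asked whether the composite
\[
\cC\longrightarrow\CZ\longrightarrow\CZhat
\]
is an isomorphism \cite[Problem 1.31]{Kirby}.

The second map is far from surjective. A.~Levine \cite{ALevine} showed that its cokernel is nontrivial, and Hom, Levine and Lidman \cite{HLL} showed that it is infinitely generated. Zhou \cite{Zhou} found a $\Z^\infty$ subgroup, which Dai, Hom, Stoffregen and Truong \cite{DHST} proved to be a summand. Hom, Stoffregen and Zhou \cite{HSZ} gave the corresponding statement for surfaces: a knot in a homology sphere can be arbitrarily far, in genus, from all knots in $S^3$.

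Much less is known about the first map. Its injectivity is the question of whether a knot that is slice in a homology ball is slice in $B^4$; see \cite[Question 1.5]{Hom} and the introduction of \cite{Zhou}. The difficulty is that the usual obstructions, from signatures and Milnor invariants to Heegaard Floer homology, hold in every homology ball. Rational homology balls behave differently, since the figure-eight knot is slice in one \cite{Kawauchi}. Gauge theory can detect the fundamental group of an integer homology ball \cite{Taubes,Daemi}, but it does so through the fundamental group of the boundary.

We therefore ask a broader question. Does a knot or link in $S^3$ ever bound a simpler surface in a homology ball than it does in $B^4$? To our knowledge no example was known, in either category. Throughout, a \emph{surface bounded by} an oriented link $L$ is compact, oriented, properly embedded and without closed components. The \emph{topological slice Euler characteristic} $\chitop(L)$ is the largest Euler characteristic of a locally flat such surface in $B^4$. For a knot it is one minus twice the topological slice genus, and in general it equals the number of components exactly when $L$ is topologically slice. The answer to the question is yes.

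\begin{theorem}\label{thm:main}
There is a smooth homology ball $X$ with $\d X=S^3$ such that, for every $r>0$, some oriented link $L\subset S^3$ bounds a smooth surface $S\subset X$ with
\[
\chi(S)\geqslant\chitop(L)+r .
\]
\end{theorem}

In fact a link can prescribe much of the fundamental group of the ball. For the rest of the paper,
\begin{equation}\label{eq:pres}
G=\langle x_1,\dots,x_n\mid w_1,\dots,w_n\rangle,\qquad n\geqslant2,
\end{equation}
is a balanced presentation of a perfect group. The fundamental group of every homology $3$-sphere has such a presentation.

\begin{definition}
A group $H$ \emph{carries the unitary representations of $G$} if it has elements $g_1,\dots,g_n$ with the following property. For every $N$ and every $\rho\co G\to U(N)$, there is $\rho'\co H\to U(N)$ with $\rho'(g_s)=\rho(x_s)$ for all $s$.
\end{definition}

\begin{theorem}\label{thm:group}
For every $G$ as in \eqref{eq:pres} there is an oriented link $L\subset S^3$ with the following properties. Maximize $\chi$ over all locally flat surfaces bounded by $L$ in all topological homology balls with boundary $S^3$.
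\begin{enumerate}
\item The maximum is attained by a smooth surface in a smooth homology ball with fundamental group $G$.
\item If the maximum is attained in $X$, then $\pi_1(X)$ carries the unitary representations of $G$.
\end{enumerate}
In particular, for every $r$ there is a link for which each such $\pi_1(X)$ needs at least $r$ generators.
\end{theorem}

So no finite collection of homology balls is optimal for all links. Our obstruction rests on the following algebraic result. For a group $\pi$ we write $\pi_k$ for the lower central series, with $\pi_1=\pi$, and $\pi_\omega=\bigcap_k\pi_k$. We call $g_1,\dots,g_n\in\pi$ a \emph{nilpotent basis} if the map from the free group $F$ of rank $n$ that they define induces isomorphisms $F/F_k\to\pi/\pi_k$ for all $k$.

\begin{theorem}\label{thm:extend}
Let $g_1,\dots,g_n$ be a nilpotent basis of a finitely generated group $\pi$. For any $A_1,\dots,A_n\in U(N)$ there is a homomorphism $\pi/\pi_\omega\to U(N)$ that sends each $g_s$ to $A_s$.
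\end{theorem}

Gerstenhaber and Rothaus \cite{GR} proved by a degree argument that unitary representations extend when one adds generators and equally many homologically independent relations. In Theorem~\ref{thm:extend} there is no control on the number of relations. We apply a degree argument modulo $2$ to one part of the representation variety. The use of mod $2$ fundamental classes of real representation varieties in concordance goes back to Agol \cite{Agol}.

The links are explicit. Two surfaces bounded by the same link have \emph{the same type} if they are homeomorphic relative to the link. Let $\ell_j$ be the length of $w_j$.

\begin{proposition}\label{prop:link}
There are a link $L_G\subset S^3$ with $3n+\sum_j\ell_j$ components and a smooth homology ball $X_G$, with $\d X_G=S^3$ and $\pi_1(X_G)\cong G$, such that:
\begin{enumerate}
\item\label{it:exists} $L_G$ bounds a smooth surface $S_G\subset X_G$ with $3n$ components, all planar;
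\item\label{it:forces} if $L_G$ bounds a locally flat surface of the same type as $S_G$ in a topological homology ball $X$ with $\d X=S^3$, then $\pi_1(X)$ carries the unitary representations of $G$.
\end{enumerate}
\end{proposition}

For example, the binary icosahedral group, a subgroup of $SU(2)$, has the presentation
\begin{equation}\label{eq:ico}
\langle x,y\mid x^{-2}yxy,\ y^{-4}xyx\rangle .
\end{equation}
This gives an $18$-component link that bounds two disks, two annuli and two more planar surfaces, all disjoint, in a smooth homology ball. It bounds no locally flat surface of that type in $B^4$.

The idea is as follows. An arc on a surface that joins two boundary components determines an element of the fundamental group of the complement of the disks, and this element need not come from $S^3$. Linking numbers force these elements to solve the equations $w_j(g_1,\dots,g_n)=u_j$ modulo $\pi_\omega$, where the $u_j$ are meridians of the disks. Theorem~\ref{thm:extend} then produces nontrivial representations that kill the meridians.

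\begin{remark}
We do not decide whether $\cC\to\CZ$ is injective, nor whether a link in $S^3$ that is slice in a homology ball is slice. The argument needs surface components with several boundary circles. It also needs more than one surface component, because the complement of a connected surface has $\pi/\pi_\omega\cong\Z$.
\end{remark}

The same comparison can be made for embeddings of $3$-manifolds. Using Daemi's work, McDonald \cite{McDonald} found homology $3$-spheres that embed smoothly in a homology $4$-sphere but not smoothly in $S^4$. By Freedman's theorem \cite{Freedman}, his examples do have locally flat embeddings in $S^4$. Our method gives topological examples.

\begin{theorem}\label{thm:embed}
For every $G$ as in \eqref{eq:pres} there is a closed orientable $3$-manifold $M$, with $H_1(M)\cong\Z^{2n}$, such that:
\begin{enumerate}
\item $M$ embeds smoothly in a smooth homology $4$-sphere with fundamental group $G$;
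\item if $M$ has a locally flat embedding in a topological homology $4$-sphere $W$, then $\pi_1(W)$ carries the unitary representations of $G$.
\end{enumerate}
In particular, there is a closed $3$-manifold with first homology $\Z^4$ that embeds smoothly in a homology $4$-sphere and has no locally flat embedding in $S^4$.
\end{theorem}

\subsection*{Organization}
Section~\ref{sec:prelim} recalls some facts about nilpotent quotients and signature defects. In Section~\ref{sec:links} we construct $L_G$ and deduce Theorems~\ref{thm:main} and~\ref{thm:group} from Proposition~\ref{prop:link}. Section~\ref{sec:intersection} proves Proposition~\ref{prop:link}\eqref{it:forces} using Theorem~\ref{thm:extend}, which is proved in Section~\ref{sec:extend}. Section~\ref{sec:embed} proves Theorem~\ref{thm:embed}.

\section{Nilpotent quotients and signature defects}\label{sec:prelim}

This section collects standard material. Homology has integer coefficients unless stated otherwise, and $\F=\Z/2\Z$. Locally flat surfaces in topological $4$-manifolds have normal bundles \cite[Section 9.3]{FQ}, so their complements are homotopy equivalent to compact manifolds.

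\begin{lemma}[Stallings \cite{Stallings}, Dwyer \cite{Dwyer}]\label{lem:stallings}
Suppose that $g_1,\dots,g_n\in\pi$ represent a basis of $H_1(\pi)\cong\Z^n$, and that $H_2(\pi)\to H_2(\pi/\pi_k)$ is zero for all $k$. Then $g_1,\dots,g_n$ is a nilpotent basis.
\end{lemma}

\begin{proof}
For $k\geqslant2$ there is a natural exact sequence
\[
H_2(\pi)\to H_2(\pi/\pi_k)\to\pi_k/\pi_{k+1}\to0 .
\]
Hence $\pi_k/\pi_{k+1}\cong H_2(\pi/\pi_k)$, and the same holds for the free group. The lemma follows by induction on $k$.
\end{proof}

Free nilpotent groups are residually finite $2$-groups. So if $\pi$ has a nilpotent basis, an element lies in $\pi_\omega$ exactly when it dies in every quotient of $\pi$ that is a finite $2$-group.

\begin{lemma}\label{lem:cover}
Let $V$ be homotopy equivalent to a compact manifold, and let $\widetilde V\to V$ be a regular cover whose group $\Gamma$ is a finite $2$-group. Then
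\[
\dim H_2(\widetilde V;\Q)\leqslant|\Gamma|\dim H_2(V;\F).
\]
\end{lemma}

\begin{proof}
The module $\F[\Gamma]$ has a filtration with $|\Gamma|$ quotients, each the trivial module $\F$. The long exact sequences give the bound for $H_2(\widetilde V;\F)$, and the universal coefficient theorem gives it over $\Q$.
\end{proof}

The next lemma is used only in Section~\ref{sec:embed}. Let $M$ be a closed oriented $3$-manifold and $\phi\co\pi_1(M)\to\Gamma$ a homomorphism to a finite group. If $M$ bounds a compact oriented topological $4$-manifold $V$ over which $\phi$ extends, set
\[
\sigma(M,\phi)=\frac{1}{|\Gamma|}\sign\widetilde V-\sign V .
\]
This does not depend on $V$, because the signature of closed manifolds is multiplicative under finite covers.

Let $\gamma_1,\dots,\gamma_q$ be a framed link in $M_0=\#^mS^1\times S^2$, and let $J\subset S^3$ be a knot. The \emph{infection} $M$ is obtained by replacing a tubular neighborhood of each $\gamma_i$ by the exterior of $J$, compatibly with orientations. The longitude of $J$ is glued to the meridian of $\gamma_i$, and the meridian of $J$ to the framed push-off. Collapsing the exteriors to solid tori gives a homology equivalence $M\to M_0$. The kernel of $\pi_1(M)\to\pi_1(M_0)$ is normally generated by the commutator subgroups of the knot groups. Since a knot group has only cyclic nilpotent quotients, this kernel lies in $\pi_1(M)_\omega$.

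\begin{lemma}[cf.\ {\cite[Proposition 3.2]{COT}}, \cite{ChaDefects}]\label{lem:infect}
Let $\phi\co\pi_1(M)\to\pi_1(M_0)\to\Gamma$ be a homomorphism to a finite $2$-group, and let $d_i$ be the order of the image of $\gamma_i$. If $\sigma_J$ is the Levine--Tristram signature, then
\[
\sigma(M,\phi)=\pm\sum_{i=1}^q\frac1{d_i}\sum_{k=1}^{d_i-1}\sigma_J\big(e^{2\pi\sqrt{-1}\,k/d_i}\big).
\]
\end{lemma}

\begin{proof}
Let $V_J$ be a $4$-manifold bounded by the $0$-surgery on $J$, with infinite cyclic fundamental group generated by the meridian. For $d$ a prime power, its $d$-fold cover has signature $d\sign V_J+\sum_k\sigma_J(e^{2\pi\sqrt{-1}\,k/d})$. Glue a copy of $V_J$ to $\natural^mS^1\times B^3$ along a neighborhood of each $\gamma_i$, using the surgery solid torus. The result has boundary $M$. The $1$-handlebody and its covers have no second homology, and the first homology of each lifted solid torus injects into that of the corresponding cover of $V_J$. So the signatures add.
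\end{proof}

\section{The links and the homology balls}\label{sec:links}

Write $w_j=y_{j1}y_{j2}\cdots y_{j\ell_j}$, where each letter $y_{jk}$ is some $x_s^{\pm1}$. Since $G$ is perfect, the matrix of exponent sums of the $w_j$ is invertible over $\Z$.

\subsection*{The handles}
Let $U=U_1\cup\dots\cup U_n\subset S^3$ be an unlink bounding disjoint disks $\Delta_j$. The set $\Omega=S^3\setminus\bigcup_j\Delta_j$ is simply connected, and we use it as a base point. Let $u_j\in\pi_1(S^3\setminus U)$ be the meridian that crosses $\Delta_j$ once and otherwise stays in $\Omega$.

Attach $n$ oriented $1$-handles to the top of $S^3\times[0,1]$. The $s$-th handle is a copy of $D^3\times[0,1]$, attached along two balls $B_s^0,B_s^1\subset\Omega$. Make the following choices in its $D^3$ factor.
\begin{itemize}
\item For each letter $y_{jk}=x_s^{\pm1}$, choose a half-disk $\delta_{jk}$ bounded by an arc $c_{jk}\subset\d D^3$ and a properly embedded arc $c'_{jk}$. The half-disks are pairwise disjoint.
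\item Choose a knot $a_s$ in the interior that misses the arcs $c'_{jk}$ and meets each $\delta_{jk}$ transversely, with algebraic intersection number $\pm3^k$.
\end{itemize}
The knot $a_s$ has copies $a_s^0\subset B_s^0$ and $a_s^1\subset B_s^1$. Likewise $\delta_{jk}$ has an \emph{initial} copy $\delta^-_{jk}$ and a \emph{terminal} copy $\delta^+_{jk}$. If $y_{jk}=x_s$, the initial copy is the one in $B_s^0$. If $y_{jk}=x_s^{-1}$, it is the one in $B_s^1$.

With $k$ taken modulo $\ell_j$, join $\delta^+_{jk}$ to $\delta^-_{j,k+1}$ by a band attached along the copies of $c_{jk}$ and $c_{j,k+1}$. The bands are pairwise disjoint, and they miss $U$ and the interiors of the balls $B_s^i$. For $k<\ell_j$ the band lies in $\Omega$. For $k=\ell_j$ its core, traversed from $\delta^+_{j\ell_j}$ to $\delta^-_{j1}$, represents $u_j^{-1}$. Adding a half twist if necessary, we arrange that for each $j$ the bands and the strips $c_{jk}\times[0,1]$ form an annulus $N_j$.

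Attach a $2$-handle along the core of each $N_j$, with the framing given by $N_j$. The result is a homology cobordism $Z$ from $S^3$ to a homology sphere $Y$, with $\pi_1(Z)\cong G$. Set
\[
X_G=Z\cup_Y\overline Z\cup B^4 ,
\]
where $\overline Z$ is a mirror copy of $Z$. This is a smooth homology ball with boundary $S^3\times\{0\}$. Since $\pi_1(Y)\to\pi_1(Z)$ is onto, $\pi_1(X_G)\cong G$.

\subsection*{The link}
Let $E_{jk}\subset S^3\setminus U$ be the disk formed by $\delta^+_{jk}$, $\delta^-_{j,k+1}$ and the band between them. Put $p_{jk}=\d E_{jk}$, and define
\[
L_G=U\ \cup\ \bigcup_s\,(a_s^0\cup a_s^1)\ \cup\ \bigcup_{j,k}p_{jk}.
\]

\begin{proof}[Proof of Proposition \ref{prop:link}\eqref{it:exists}]
Start with $L_G\times[0,1]\subset S^3\times[0,1]$ and cap it off as follows.

The handles are attached away from $U$. So $U\times[0,1]$ continues through its mirror image in $\overline Z$, and is capped by disjoint disks in $B^4$. This gives disks $D_1,\dots,D_n$.

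The annulus $a_s\times[0,1]$ in the $s$-th $1$-handle joins $a_s^0$ to $a_s^1$. This gives annuli $A_1,\dots,A_n$.

The two circles of $\d N_j$ bound parallel copies of the core of the $j$-th $2$-handle. Join these two disks by the $\ell_j$ strips $c'_{jk}\times[0,1]$ inside the $1$-handles. The result is connected, has Euler characteristic $2-\ell_j$, and has boundary $\bigcup_kp_{jk}$. It is therefore a sphere with $\ell_j$ holes, and it gives a planar surface $P_j$.

These $3n$ surfaces are pairwise disjoint. After rounding corners, their union is the required surface $S_G$. We orient it arbitrarily, and orient $L_G$ as its boundary.
\end{proof}

The proof of part \eqref{it:forces} occupies the next two sections. We first explain how Proposition~\ref{prop:link} implies the theorems. The following lemma uses extra meridians to turn a statement about the type of a surface into one about its Euler characteristic.

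\begin{lemma}\label{lem:markers}
Let $L\subset S^3$ bound a smooth surface $S$, with planar components, in a smooth homology ball $X_0$. There is an oriented link $L^+\supset L$ such that:
\begin{enumerate}
\item $L^+$ bounds a smooth surface in $X_0$ of Euler characteristic $\chi(S)$;
\item if $L^+$ bounds a locally flat surface $S'$ in any homology ball with boundary $S^3$, then $\chi(S')\leqslant\chi(S)-\beta$. Here $\beta$ is the number of components of $S$ whose boundary is not the boundary of a planar component of $S'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K_1,\dots,K_b$ be the components of $L$. The surface $S$ partitions them into $c$ \emph{classes}, and $\chi(S)=2c-b$. Choose integers $\omega_1,\dots,\omega_b$ so that, for $I\subset\{1,\dots,b\}$, the sum $\omega(I)=\sum_{i\in I}\omega_i$ vanishes exactly when $I$ is a union of classes. A generic vector with zero sum on each class has this property. After scaling, every nonzero $\omega(I)$ has absolute value at least $3b$.

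Form $L^+$ by adding $|\omega_i|$ small meridians of each $K_i$, oriented to have linking number $\operatorname{sgn}\omega_i$ with $K_i$. Call them \emph{markers}, and let $2m$ be their number. Within each class, pair the positive markers with the negative ones. Join each pair by the normal circle bundle of $S$ over an arc, using a different radius for each pair. These annuli are disjoint from each other and from $S$, which proves (1).

For (2), let $g$ be the total genus of $S'$. Let $m'$ be the number of components of $S'$ bounded only by markers. The remaining $c'$ components partition $\{1,\dots,b\}$ into sets $I_1,\dots,I_{c'}$. Then
\begin{equation}\label{eq:deficit}
\chi(S)-\chi(S')=2(c-c')+2(m-m')+2g .
\end{equation}
In a homology ball, the boundaries of disjoint surfaces have total linking number zero. Markers do not link each other. So a component bounded only by markers has equally many positive and negative markers on each $I_t$. It thus has at least two markers, and at least $\sum_t|\omega(I_t)|$ markers lie on no such component. Hence
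\[
2(m-m')\geqslant\sum_t|\omega(I_t)| .
\]
If some $\omega(I_t)\neq0$, then \eqref{eq:deficit} is at least $-2b+3b\geqslant\beta$.

Otherwise each $I_t$ is a union of classes. At most $2(c-c')$ classes share a component of $S'$ with another class. Of the others, at most $2(m-m')$ share a component with a marker, and at most $g$ lie on a component of positive genus. Every remaining class bounds a planar component of $S'$. So $\beta$ is at most the right side of \eqref{eq:deficit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $G$ be given by \eqref{eq:ico}, and let $X=X_G$. Take $r$ parallel copies of $S_G$, and apply Lemma~\ref{lem:markers} to their union $S$. Suppose $L^+$ bounds a locally flat surface $S'\subset B^4$. The trivial group does not carry the unitary representations of $G$. So by Proposition~\ref{prop:link}\eqref{it:forces}, each of the $r$ copies of $S_G$ has a component that is counted by $\beta$. Therefore $\chi(S')\leqslant\chi(S)-r$.
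\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:group}]
Apply Lemma~\ref{lem:markers} to $S_G$ and take $L=L_G^+$. The maximum is $\chi(S_G)$, and it is attained smoothly in $X_G$. A surface that attains it has $\beta=0$. It therefore contains a surface of the same type as $S_G$, and Proposition~\ref{prop:link}\eqref{it:forces} applies.

For the last statement, let $G$ be the free product of $r$ copies of \eqref{eq:ico}, so that $\Hom(G,SU(2))$ has dimension $3r$. The group $\pi_1(X)$ is perfect, so its representations in $U(2)$ lie in $SU(2)$. Thus $\Hom(G,SU(2))$ is contained in the image of $\Hom(\pi_1(X),SU(2))$ under a polynomial map. If $\pi_1(X)$ has $q$ generators, the latter set has dimension at most $3q$. Hence $q\geqslant r$.
\end{proof}

\section{Intersection numbers in the disk complement}\label{sec:intersection}

In this section we prove Proposition~\ref{prop:link}\eqref{it:forces}, assuming Theorem~\ref{thm:extend}. Let $L_G$ bound disjoint locally flat disks $D'_j$, annuli $A'_s$ and planar surfaces $P'_j$ in a homology ball $X$, with the same boundaries as $D_j$, $A_s$ and $P_j$.

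Attach an external collar $S^3\times[-1,0]$ to $X$, and extend the disks $D'_j$ across it as products. Let $V$ be the complement of the extended disks, and let $\pi$ be its fundamental group. By Mayer--Vietoris, $V$ has the homology of a wedge of $n$ circles, and $u_1,\dots,u_n$ is a basis of $H_1(V)$. In particular $H_2(\pi)=0$. By van Kampen's theorem,
\begin{equation}\label{eq:vk}
\pi_1(X)=\pi/\langle\!\langle u_1,\dots,u_n\rangle\!\rangle .
\end{equation}
A path in $V$ with both ends in the simply connected set $\Omega\times[-1,0]$ determines an element of $\pi$. Let $g_s\in\pi$ be the class of an arc on $A'_s$ from $a_s^0$ to $a_s^1$.

\begin{lemma}\label{lem:equations}
For each $j$ we have $w_j(g_1,\dots,g_n)=u_j$ in $\pi/\pi_\omega$.
\end{lemma}

The proof computes Wall intersection numbers from a link in the boundary, in the spirit of Schneiderman's linking numbers \cite{Schneiderman}.

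\begin{proof}
By Lemma~\ref{lem:stallings}, $\pi$ has a nilpotent basis. So it suffices to prove the equation in each quotient $\Gamma$ of $\pi$ that is a finite $2$-group. Fix $j$ and drop it from the subscripts of $\delta$, $E$, $y$ and $\ell$.

We close up the surfaces in the collar. Extend $P'_j$ as a product to level $-1/3$, and cap it with the disks $E_k$. Extend $A'_s$ to level $-2/3$, and cap it with null-homotopies of $a_s^0$ and $a_s^1$ in the balls $B_s^0$ and $B_s^1$. This gives maps of spheres $\widehat P$ and $\widehat A_s$ into $V$. They meet only at level $-1/3$, at the points where the half-disks $\delta_k^\pm$ meet the knots $a_s^i$, and these intersections are transverse.

Base $\widehat P$ at $\delta_1^-$, and base $\widehat A_s$ at $a_s^0$. Let $h_k\in\Gamma$ be the class of a path on the sphere $\widehat P$ from $\delta_1^-$ to $\delta_k^+$, and put $h_0=1$. For $k<\ell$ the disk $E_k$ lies in $\Omega$, so a path from $\delta_1^-$ to $\delta_{k+1}^-$ also has class $h_k$. The disk $E_\ell$ leads from $\delta_\ell^+$ back to $\delta_1^-$ by a path of class $u_j^{-1}$. Hence
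\begin{equation}\label{eq:ends}
h_0=1,\qquad h_\ell=u_j .
\end{equation}

Let $\lambda_s\in\Z[\Gamma]$ be the equivariant intersection number of $\widehat P$ and $\widehat A_s$. Each intersection point contributes, with its sign, the class of the loop that goes out along $\widehat P$ and returns along $\widehat A_s$. Thus $\lambda_s$ is a sum over the letters $y_k=x_s^{\pm1}$, and the $k$-th letter contributes
\[
\begin{aligned}
&3^k\big(\pm h_{k-1}\pm h_kg_s^{-1}\big)&&\text{if }y_k=x_s,\\
&3^k\big(\pm h_{k-1}g_s^{-1}\pm h_k\big)&&\text{if }y_k=x_s^{-1}.
\end{aligned}
\]
The coefficients of $\lambda_s$ are intersection numbers of lifts of the two spheres to the $\Gamma$-cover $\widetilde V$. By Lemma~\ref{lem:cover}, $H_2(\widetilde V;\Q)=0$. So $\lambda_s=0$.

It follows that each contribution is zero. Otherwise, take the least $k$ with a nonzero contribution, and divide by $3^k$. We would get a nonzero element of $\Z[\Gamma]$ that is divisible by $3$ and whose coefficients have absolute value at most $2$. Therefore $h_k=h_{k-1}g_s^{\pm1}$ whenever $y_k=x_s^{\pm1}$. Together with \eqref{eq:ends}, this gives $w_j(g_1,\dots,g_n)=u_j$ in $\Gamma$.
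\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:link}\eqref{it:forces}]
By Lemma~\ref{lem:equations}, the $g_s$ generate $H_1(\pi)\cong\Z^n$. So they form a nilpotent basis, by Lemma~\ref{lem:stallings}. Given $\rho\co G\to U(N)$, Theorem~\ref{thm:extend} provides $\rho'\co\pi/\pi_\omega\to U(N)$ with $\rho'(g_s)=\rho(x_s)$. By Lemma~\ref{lem:equations} again, $\rho'(u_j)=\rho(w_j)=1$. By \eqref{eq:vk}, $\rho'$ defines a representation of $\pi_1(X)$.
\end{proof}

\section{Extending unitary representations}\label{sec:extend}

In this section we prove Theorem~\ref{thm:extend}. Write $K=U(N)$ and $d=n\dim K$. We regard $K$ as a compact real algebraic set. We use three facts from the literature.
\begin{itemize}
\item A semialgebraic set and its Zariski closure have the same dimension \cite[Proposition 2.8.2]{BCR}.
\item A compact real algebraic set $C$ of dimension $d$ has a fundamental class $[C]\in H_d(C;\F)$. It is represented by the sum of the $d$-simplices of any semialgebraic triangulation, and does not depend on the triangulation \cite{BH}, \cite[Sections 11.1 and 11.3]{BCR}.
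\item Let $T=(\Z/2\Z)^N$ act linearly on a compact real algebraic set $C$. By Borel's localization theorem, every class in the kernel of $H_T^*(C;\F)\to H_T^*(C^T;\F)$ is annihilated by a nonzero element of the polynomial ring $H^*(BT;\F)$ \cite[Section 3.1]{AP}.
\end{itemize}

The $g_s$ generate $H_1(\pi)$. So we may complete them to a generating set of $\pi$ by finitely many elements $z_1,\dots,z_m$ of the commutator subgroup. Let $E$ be the free group on the symbols $g_s$ and $z_i$. Choose words $v_i\in[E,E]$ with $z_i=v_i$ in $\pi$, and put
\[
Q=E/\langle\!\langle z_1v_1^{-1},\dots,z_mv_m^{-1}\rangle\!\rangle .
\]
The representations of $Q$ form the real algebraic set
\[
R=\{(A,B)\in K^n\times K^m\mid B_i=v_i(A,B)\text{ for all }i\}.
\]
Let $o\in R$ be the trivial representation. Since $v_i\in[E,E]$, its derivative at $o$ is zero. By the implicit function theorem, there is a neighborhood of $o$ in which $R$ is the graph of a real analytic map $\zeta\co\mathcal O\to K^m$. Here $\mathcal O$ is a neighborhood of $1\in K^n$. Using balls for the operator norm, we may take $\mathcal O$ connected, and the graph semialgebraic and invariant under conjugation.

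Let $C\subset R$ be the Zariski closure of this graph. It is a compact real algebraic set of dimension $d$, invariant under conjugation, and it agrees with the graph near $o$. Let $f\co C\to K^n$ be the projection. Theorem~\ref{thm:extend} follows at once from the next two lemmas.

\begin{lemma}\label{lem:factor}
Every point of $C$ is a representation of $\pi/\pi_\omega$.
\end{lemma}

\begin{proof}
Let $F$ be the free group on the $g_s$. The map $F/F_k\to Q/Q_k$ is onto on abelianizations, and hence onto. Its composite with $Q/Q_k\to\pi/\pi_k$ is an isomorphism. So $Q/Q_k\to\pi/\pi_k$ is injective.

Let $v\in E$ be a word whose image lies in $\pi_\omega$. For every $k$, it is then equal in $Q$ to a word in $E_k$. A word in $E_k$, evaluated on matrices within $\epsilon$ of the identity, equals $1+O(\epsilon^k)$. So the analytic map $A\mapsto v(A,\zeta(A))-1$ vanishes to infinite order at $1$, and therefore vanishes on $\mathcal O$. The equation $v=1$ is polynomial, so it holds on all of $C$.
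\end{proof}

\begin{lemma}\label{lem:onto}
The map $f\co C\to K^n$ is onto.
\end{lemma}

\begin{proof}
All coefficients in this proof are $\F$. Since $K^n$ is a closed connected $d$-manifold, it suffices to show that $f_*[C]\neq0$. The map $f$ is a local homeomorphism at $o$. So $f^{-1}(1)=\{o\}\sqcup C_0$ with $C_0$ compact, and $o$ contributes $1$ to the degree. We must show that $C_0$ contributes $0$.

Let $T\subset K$ be the group of diagonal matrices with entries $\pm1$, acting by conjugation. A point of $C^T$ consists of diagonal matrices. It is thus an abelian representation, and has $B_i=v_i(A,B)=1$. Hence $o$ is the only fixed point in $f^{-1}(1)$, and $C_0\cap C^T=\emptyset$.

The cohomology of $C$ vanishes above degree $d$. So the spectral sequence of the Borel construction has an edge map $H_T^{p+d}(C)\to H^p(BT;H^d(C))$. Evaluating on the invariant class $[C]$ gives an $H^*(BT)$-linear map
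\[
I\co H_T^{*}(C)\longrightarrow H^{*-d}(BT).
\]
In degree $d$, it forgets the action and evaluates on $[C]$.

Let $\theta\in H^d_T(K^n,K^n\setminus\{1\})$ be the equivariant Thom class of the fixed point $1$. By excision,
\[
f^*\theta=\theta_o+\theta_0\in H_T^d(C,C\setminus\{o\})\oplus H_T^d(C,C\setminus C_0).
\]
Regard these as classes in $H^d_T(C)$. The mod $2$ degree of $f$ is $I(\theta_o)+I(\theta_0)$, and $I(\theta_o)=1$. The class $\theta_0$ restricts to zero on $C\setminus C_0$, which contains $C^T$. By localization, $e\,\theta_0=0$ for some nonzero $e\in H^*(BT)$. Then $e\,I(\theta_0)=0$, and so $I(\theta_0)=0$. The degree is therefore $1$.
\end{proof}

\begin{remark}
Localization is not needed for Theorem~\ref{thm:main}. If $X$ is simply connected, then by \eqref{eq:vk} and Lemma~\ref{lem:equations} the $g_s$ normally generate $\pi/\pi_\omega$. So $C_0$ is empty.
\end{remark}

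\begin{remark}
J.~Levine's algebraic closure of a free group $F$ is a direct limit of finitely presented groups $\pi$ for which $F\to\pi$ is homologically $2$-connected and normally surjective \cite{JLevine}. Dropping normal surjectivity gives the closure studied by Cha \cite{ChaClosure}. The two closures differ for $F=\langle u_1,u_2\rangle$. With $w_1,w_2$ as in \eqref{eq:ico}, the equations $w_j(g_1,g_2)=u_j$ have a solution in Cha's closure, because $u_j\mapsto w_j$ defines a $2$-connected map of free groups. A solution in Levine's closure would lie in one of the groups $\pi$, and would be a nilpotent basis there. Theorem~\ref{thm:extend} would then give a nontrivial representation of $\pi$ that kills $u_1$ and $u_2$.
\end{remark}

\begin{remark}
For links in homology spheres other than $S^3$, the fundamental group is already detected by disks. Let $Z_0$ be a $4$-dimensional $2$-handlebody realizing \eqref{eq:pres}. The belt circles of its $2$-handles form a link $U\subset\d Z_0$ that is smoothly slice in the homology ball $Z_0$. Suppose $U$ bounds locally flat disks in a homology ball $X$, and let $\pi$ be the group of their complement. The longitudes of $U$ die in $\pi$. So $\pi$ receives a map from the fundamental group of the $0$-surgery on $U$. That group is free on the $x_s$, and the meridians of $U$ are conjugate in it to the $w_j$. By Lemma~\ref{lem:stallings} and Theorem~\ref{thm:extend}, $\pi_1(X)$ carries the unitary representations of $G$. For the presentation \eqref{eq:ico}, the link $U$ is therefore not slice in any contractible topological $4$-manifold. Compare Daemi's results in the smooth category \cite{Daemi}.
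\end{remark}

\section{A $3$-manifold that does not embed in $S^4$}\label{sec:embed}

In this section we prove Theorem~\ref{thm:embed}. We split a homology $4$-sphere along $\#^{2n}S^1\times S^2$, and then infect this manifold so that it remembers the fundamental groups of both sides. The use of infection to force curves to die follows Cochran, Orr and Teichner \cite{COT}. For nilpotent quotients of complementary regions, see also Hillman \cite{Hillman}.

\subsection*{The construction}
Let $M_0=\#^{2n}S^1\times S^2$. Its fundamental group is free on generators $b_1,\dots,b_n,x_1,\dots,x_n$. Put $r_j=b_jw_j(x_1,\dots,x_n)$. The $b_j$ and $r_j$ together form a basis of $H_1(M_0)$.

Let $X_1=(\natural^nD^2\times S^2)\,\natural\,(\natural^nS^1\times B^3)$, with boundary $M_0$, so that the $b_j$ are represented by the circles $\d D^2\times\{\mathrm{pt}\}$. The automorphism that sends $b_j$ to $r_j$ and fixes each $x_s$ is realized by a diffeomorphism of $M_0$ \cite{LP}. Let $X_2$ be a second copy of $X_1$, with its boundary identified with $M_0$ by this diffeomorphism. Then $W_0=X_1\cup_{M_0}X_2$ has fundamental group $G$ and Euler characteristic $2$. So it is a homology $4$-sphere.

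The classes $b_i$ are represented by a framed link that bounds disjoint framed disks in $X_1$. The classes $r_j$ are represented by a framed link, disjoint from the first, that bounds disjoint framed disks in $X_2$. For each pair $(i,j)$, take a new framed parallel copy of the $i$-th circle of the first link and of the $j$-th circle of the second. Thicken the two copies to annuli using the framings. Drag a finger of each annulus to a point near the base point, so that the cores represent $b_i$ and $r_j$, and plumb the annuli there. We obtain disjoint punctured tori in $M_0$. Their boundaries $\gamma_{ij}$ represent $[b_i,r_j]^{\pm1}$ up to conjugacy.

Push the punctured tori into $X_1$ and compress them along the disks there. Do the same in $X_2$. This shows that the $\gamma_{ij}$ are the equators of disjoint smooth $2$-spheres $\Sigma_{ij}\subset W_0$, each meeting $M_0$ only in its equator. A product neighborhood $\Sigma_{ij}\times D^2$ induces a framing of $\gamma_{ij}$.

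Let $J$ be the connected sum of $2n+1$ right-handed trefoils. Let $M$ be the infection of $M_0$ by $J$ along all the $\gamma_{ij}$.

\begin{proof}[Proof of Theorem \ref{thm:embed}(1)]
Regard $J\subset S^3\subset S^4$ as a circle in $S^4$. Its exterior is simply connected and has Euler characteristic $2$. It meets $S^3$ in the exterior of the knot $J$. Its boundary is $S^2\times S^1$, where the equator of $S^2$ is the meridian of $J$ and $S^1$ is the longitude. Replace each $\Sigma_{ij}\times D^2$ by this exterior, matching the product structures and the equators. This changes neither the fundamental group nor the Euler characteristic. The result is a smooth homology $4$-sphere with fundamental group $G$, in which $M_0$ has been replaced by $M$.
\end{proof}

\subsection*{The obstruction}
Now let $M\subset W$ be any locally flat embedding in a homology $4$-sphere. It separates $W$ into compact manifolds $V_1$ and $V_2$. By Mayer--Vietoris,
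\begin{equation}\label{eq:mv}
H_q(M)\cong H_q(V_1)\oplus H_q(V_2),\qquad q=1,2,
\end{equation}
and the same holds with coefficients in $\F$. Let $V$ be either side, and let $\pi$ be its fundamental group. By Section~\ref{sec:prelim}, the map from the fundamental group of $M$ to $\pi/\pi_\omega$ factors through that of $M_0$. So we may regard $b_i$, $r_j$ and $x_s$ as elements of $\pi/\pi_\omega$.

\begin{lemma}\label{lem:commute}
Any elements of $\pi$ representing a basis of $H_1(V)$ form a nilpotent basis. Moreover, $[b_i,r_j]=1$ in $\pi/\pi_\omega$ for all $i$ and $j$.
\end{lemma}

\begin{proof}
By \eqref{eq:mv}, $H_1(V)$ is free abelian and $H_2(M)\to H_2(V)\to H_2(\pi)$ is onto. The composite to $H_2(\pi/\pi_k)$ factors through the second homology of a free group, so it is zero. Lemma~\ref{lem:stallings} gives the first statement.

Suppose that some $[b_i,r_j]$ is nontrivial in $\pi/\pi_\omega$. Then it survives in a quotient $\Gamma$ that is a finite $2$-group. Let $\phi$ be the induced map on the fundamental group of $M$. Since $V$ lies in a homology sphere, $\sign V=0$. By \eqref{eq:mv} and Lemma~\ref{lem:cover},
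\[
|\sigma(M,\phi)|\leqslant\dim H_2(V;\F)\leqslant2n .
\]
On the other hand, $\sigma_J\leqslant0$ everywhere, and $\sigma_J=-2(2n+1)$ at points of the unit circle with nonpositive real part. For $d=2,4,8,\dots$, at least half of the $d$-th roots of unity are such points. So Lemma~\ref{lem:infect} gives $|\sigma(M,\phi)|\geqslant2n+1$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:sides}
After relabeling the sides if necessary, every $b_i$ is trivial in $\pi/\pi_\omega$ for $V=V_1$, and every $r_j$ is trivial in $\pi/\pi_\omega$ for $V=V_2$. Both $H_1(V_1)$ and $H_1(V_2)$ have rank $n$.
\end{lemma}

\begin{proof}
Let $H=H_1(V)$, which is generated by the $b_i$ and $r_j$. Since $\pi_2/\pi_3\cong\Lambda^2H$, Lemma~\ref{lem:commute} gives $b_i\wedge r_j=0$ for all $i$ and $j$. If some $b_i$ and some $r_j$ are both nonzero in $H$, then $H$ has rank $1$. Otherwise one of the two families vanishes in $H$, and the rank is at most $n$.

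By \eqref{eq:mv}, the ranks for the two sides add up to $2n$. Since $n\geqslant2$, both ranks equal $n$. So on each side one family vanishes in homology and the other is a basis. By \eqref{eq:mv} again, different families vanish on the two sides.

Consider the side on which the $r_j$ form a basis. They generate $\pi/\pi_{k+1}$, so each $b_i$ is central in that group. It is a free nilpotent group of rank at least two, and its center is $\pi_k/\pi_{k+1}$. As this holds for all $k$, each $b_i$ is trivial in $\pi/\pi_\omega$. The other side is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:embed}(2)]
Choose loops $g_s$ in $M$ that map to the $x_s$. By Lemma~\ref{lem:sides}, they generate the first homology of each side, which has rank $n$. By Lemma~\ref{lem:commute}, they form a nilpotent basis for each side.

Let $\rho\co G\to U(N)$ be given. Theorem~\ref{thm:extend} provides representations $\rho_1$ and $\rho_2$ of the groups $\pi/\pi_\omega$ of the two sides, both sending $g_s$ to $\rho(x_s)$. Their restrictions to $M$ factor through the free group on the $b_j$ and $x_s$, and they agree on each $x_s$. By Lemma~\ref{lem:sides},
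\[
\rho_1(b_j)=1,\qquad \rho_2(b_j)=\rho_2(r_j)\,\rho(w_j)^{-1}=1 .
\]
So the restrictions are equal. By van Kampen's theorem, $\rho_1$ and $\rho_2$ combine to a representation of the fundamental group of $W$ that sends $g_s$ to $\rho(x_s)$.

The last statement of the theorem is the case of the presentation \eqref{eq:ico}.
\end{proof}

\end{document}
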